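\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\prf}{{\em Proof}. }
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\pp}[1]{\par\bigskip\refstepcounter{theorem}\label{#1}{\bf\thetheorem} --- }
\newcommand{\ka}{{\cal A}}\newcommand{\kc}{{\cal C}}\newcommand{\kg}{{\cal G}}
\newcommand{\kk}{{\cal K}}\newcommand{\kl}{{\cal L}}\newcommand{\km}{{\cal M}}
\newcommand{\kn}{{\cal N}}\newcommand{\ko}{{\cal O}}\newcommand{\kp}{{\cal P}}
\newcommand{\kr}{{\cal R}}\newcommand{\kt}{{\cal T}}\newcommand{\kx}{{\cal X}}
\newcommand{\ky}{{\cal Y}}\newcommand{\kz}{{\cal Z}}
\newcommand{\IC}{{\mathbb C}}\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\Xs}{X^{\sharp}}
\newcommand{\Def}{{\rm Def}}\newcommand{\Spec}{{\rm Spec}\,}
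\newcommand{\Hom}{{\rm Hom}}\newcommand{\End}{{\rm End}}\newcommand{\Ad}{{\rm Ad}}
\newcommand{\sHom}{{\cal H}om}\newcommand{\sEnd}{{\cal E}nd}
\newcommand{\Db}{{\rm D}^b}\newcommand{\dv}{{\rm div}\,}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\parindent0mm\Large\bf Birational Compact Hyperk\"ahler Manifolds\\ Are Derived Equivalent\par}

\bigskip\bigskip

Birational irreducible symplectic manifolds need not be isomorphic, but they are hard to tell apart. The main theorem of Huybrechts' paper \cite[Thm.~4.6]{H1} gives a reason: two such manifolds, if projective, are the special fibres of two smooth families that agree over a punctured disc. The projectivity assumption was removed in \cite{H2}. It follows that the two manifolds have the same topology and the same Hodge structures.

The conjecture of Bondal--Orlov and Kawamata \cite{BO,Kw1} predicts more, namely that their derived categories of coherent sheaves are equivalent. For hyperk\"ahler varieties this has been proved in dimension four \cite{Kw1,N2,WW}, for moduli spaces of sheaves on K3 surfaces by Halpern-Leistner \cite{HL}, and then for one deformation type at a time: for ${\rm K3}^{[n]}$-type by Maulik, Shen, Yin and Zhang \cite{MSYZ}, for type OG10 by Hartlieb and Shah \cite{HS}, and for generalized Kummer type by Donovan, Wang and Zhang \cite{DWZ} (see there for type OG6). These last proofs start from a hyperholomorphic bundle peculiar to the deformation type. We prove the statement in general (Theorem \ref{main}):

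\begin{itemize}
\item Any two birational projective manifolds carrying holomorphic symplectic forms have equivalent derived categories.
\end{itemize}

The equivalence is compatible with deformations. This gives the following strengthening of Huybrechts' theorem (Theorem \ref{family}):

\begin{itemize}
\item For birational projective irreducible symplectic manifolds, the isomorphism between the generic fibres of the two universal deformations extends to a derived equivalence of the total spaces and of all the fibres.
\end{itemize}

As for deformation equivalence, projectivity turns out to be superfluous (Theorem \ref{kaehler}):

\begin{itemize}
\item Any two bimeromorphic irreducible symplectic manifolds have equivalent derived categories.
\end{itemize}

For non-projective manifolds with $b_2=4$ or $5$, and only for these, the proof uses a contraction theorem from the recent preprint \cite{HX}.

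\bigskip
The closest earlier result is due to Kaledin \cite[Thms.~1.4, 1.6]{Ka2}. Using quantization in characteristic $p$ he constructed tilting bundles on symplectic resolutions, and showed that two symplectic resolutions of a variety $Y$ are derived equivalent \'etale locally on $Y$. The construction needs an exact symplectic form, which a compact K\"ahler manifold does not have. Our first observation is that the outcome does not depend on the form: two exact symplectic forms are joined by a line, and tilting bundles are rigid. The second is that all local constructions can be carried out at once on the non-separated union of the two resolutions. Together with a uniform bound on the number of bad quantization parameters, this yields local tilting bundles that are locally isomorphic on overlaps, and that suffices to glue the equivalences.

Sect.\ \ref{prel} collects the facts on flops and on rigidity. In Sect.\ \ref{quant} we quantize and prove independence of the form. Sect.\ \ref{gen} bounds the number of bad parameters, and Sect.\ \ref{tilt} returns to characteristic zero. The three results above are deduced in Sects.\ \ref{birat} and \ref{nonproj}.

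\bigskip
{\bf Sources.} Proposition \ref{exist} is a variant of the theorem of Bezrukavnikov and Kaledin \cite{BK}; we give a direct proof of the version we need. Twisting the quantization by powers of an ample line bundle and controlling the twists by a twistor deformation is Kaledin's idea, and Lemma \ref{twistor} is essentially \cite[Lemma 2.5]{Ka2}. Lemma \ref{traces} adapts to characteristic $p$ the argument of Etingof and Schedler \cite{ES} for the finiteness of Poisson traces. Deformations of equivalences defined by tilting bundles were studied by Hara \cite{Ha}.

\section{Preliminaries}\label{prel}

\pp{flop}
We write $\Db(X)$ for the bounded derived category of $\ko_X$-modules with coherent cohomology. A {\it symplectic flop} is a diagram
$$X\stackrel{\pi}{\longrightarrow}Y\stackrel{\pi'}{\longleftarrow}X'$$
in which $X$ and $X'$ are compact holomorphic symplectic manifolds of dimension $2n$, $Y$ is normal, and $\pi,\pi'$ are bimeromorphic with exceptional loci of codimension $\geq2$. We require a $\pi$-ample line bundle $L$ whose transform on $X'$, again called $L$, has $\pi'$-ample inverse. Both maps are isomorphisms exactly over $U:=Y_{\rm reg}$. The flop is {\it projective} if $Y$ is.

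By Grauert--Riemenschneider vanishing, $R\pi_*\ko_X=\ko_Y=R\pi'_*\ko_{X'}$. By duality $Y$ is Gorenstein, $\pi^!\ko_Y\cong\ko_X$ and $\pi'^!\ko_Y\cong\ko_{X'}$. Passing to a power of $L$, we assume that $L$ on $X$ and $L^{-1}$ on $X'$ are relatively very ample and have no higher direct images.

\pp{leaves}
Until the end of Sect.\ \ref{tilt} we fix a projective symplectic flop. Let $V\subset Y$ be Zariski open. Any symplectic form on $X_V:=\pi^{-1}(V)$ makes $V$ a Poisson variety. By \cite[Thm.~2.3]{Ka1}, $V$ is a finite union of {\it leaves}. These are smooth, connected, locally closed subvarieties of even dimension whose tangent spaces are spanned by the Hamiltonian vector fields. As $\pi$ is small, $Y\setminus U$ has codimension $\geq3$, and hence codimension $\geq4$.

\begin{lemma}\label{exact}---
Every closed point $y\in Y$ has an affine neighbourhood $V$ such that $X_V$ carries an algebraic one-form $\eta$ with $d\eta$ non-degenerate. The form $\eta$ extends to $X'_V$, and $d\eta$ is non-degenerate there too.
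\end{lemma}

\prf (Cf.\ \cite[Sect.~2.1]{Ka2}.) Let $\sigma$ be the symplectic form of $X$. Since $R^2\pi_*\ko_X=0$, the group $H^2(\pi^{-1}(y),\IC)$ is spanned by Chern classes, so it is of Hodge type $(1,1)$. Hence $[\sigma]\in F^2H^2(X)$ vanishes near the fibre. As $R^1\pi_*\ko_X=0$, we get $\sigma=d\eta_0$ for a holomorphic one-form $\eta_0$ near the fibre. Choose an algebraic local section $\eta$ of $\pi_*\Omega^1_X$ congruent to $\eta_0$ modulo ${\mathfrak m}_y^2$. Then $d\eta=\sigma$ at the points of the fibre, so $d\eta$ is non-degenerate over a neighbourhood of $y$. The last assertion holds because forms extend across codimension two and degenerate along divisors.\qed

\pp{double}
The flop has a flat model over a subring $R\subset\IC$ that is smooth over $\IZ$. By a {\it reduction} we mean the fibre $X_k\to Y_k\leftarrow X'_k$ over an algebraic closure $k$ of the residue field of a closed point of $\Spec R$. We enlarge $R$ so that smoothness, the properties listed in \ref{flop} and the bound on the codimension of $Y\setminus U$ hold for all reductions, and so that $Y_k$ is covered by reductions of pairs $(V,\eta)$ as in Lemma \ref{exact}. We shall enlarge $R$ finitely many more times.

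A Noetherian scheme $T$ over $Y$ or over $Y_k$ is {\it admissible} if the structure morphism is regular. Smooth schemes, their henselized or completed local rings, and the analytic local rings of $Y$ are examples. We put
$$\Xs_T:=X_T\cup_{U_T}X'_T .$$
This is a non-separated scheme, and $L$ is a line bundle on it. A vector bundle on $\Xs_T$ has the same sections on $\Xs_T$, $X_T$, $X'_T$ and $U_T$. We call it {\it acyclic} if its restrictions to $X_T$ and $X'_T$ have no higher direct images on $T$.

\begin{lemma}\label{vanish}---
Let $T$ be affine and admissible, and let $\ka$ be an acyclic Azumaya algebra on $\Xs_T$, for example $\ka=\ko$. Then $H^i(\Xs_T,\ka)=0$ for $i=1,2,3$. In particular $H^i(\Xs_T,\ka/\ko)=0$ for $i=1,2$.
\end{lemma}

\prf The reduced trace gives $\ka^\vee\cong\ka$, so duality gives $R\sHom(\pi_*\ka,\ko_T)\cong\pi_*\ka$. As $T$ is Gorenstein, $\pi_*\ka$ is maximal Cohen--Macaulay. Its depth along $T\setminus U_T$ is therefore at least four, and $H^1(U_T,\ka)=H^2(U_T,\ka)=0$. Now use the Mayer--Vietoris sequence.\qed

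\pp{lift}
We often use the following standard piece of obstruction theory. Let $\kg$ be a sheaf of groups, complete for a filtration by normal subgroups $\kg^j$, $j\geq1$. Suppose that $\kg^j/\kg^{j+1}$ is central in $\kg/\kg^{j+1}$ and is a coherent sheaf with $H^1=H^2=0$. Then every $\kg/\kg^1$-torsor lifts to a $\kg$-torsor, uniquely up to isomorphism.

\begin{lemma}\label{rigid}---
Let $O$ be a normal Noetherian ring and let $X_O\to\Spec O\leftarrow X'_O$ be projective morphisms that are isomorphisms over an open set $U_O$. Let $I\subset O$ be a proper ideal generated by a sequence that is regular on $O$, $X_O$ and $X'_O$. Assume that modulo $I$ these data are an admissible base change as in \ref{double}. Put $\Xs_O=X_O\cup_{U_O}X'_O$.
\begin{itemize}
\item[i)] If $O$ is $I$-adically complete, vector bundles on $\Xs_O$ are equivalent to compatible systems of vector bundles on the schemes $\Xs_{O/I^j}$.
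\item[ii)] If $O$ is excellent, local and henselian, reduction modulo $I$ is bijective on isomorphism classes of acyclic Azumaya algebras. The same holds for vector bundles $E$ with $\sEnd(E)$ acyclic.
\end{itemize}
\end{lemma}

\prf {\it i)} By Grothendieck's existence theorem a compatible system defines bundles $E$ on $X_O$ and $E'$ on $X'_O$. Their sections agree modulo each $I^j$, so $\Gamma(E)\cong\Gamma(E')$ by the theorem on formal functions. This identifies $E$ and $E'$ over $U_O$. Homomorphisms are algebraized on both sides. They agree on $U_O$, because they agree modulo all $I^j$ and every component of $U_O$ meets $U_{O/I}$.

{\it ii)} The $O/I$-modules $I^j/I^{j+1}$ are free. So the obstructions to extending an algebra $\ka$, or an isomorphism, from $O/I^j$ to $O/I^{j+1}$ lie in sums of copies of $H^2(\Xs_{O/I},\ka/\ko)$, respectively $H^1(\Xs_{O/I},\ka/\ko)$. For bundles replace $\ka/\ko$ by $\sEnd(E)$. These groups vanish by Lemma \ref{vanish}. Together with {\it i)} this gives the extensions over the completion of $O$. The functors of extensions of a given algebra, bundle or isomorphism are locally of finite presentation, so Artin approximation \cite{Po} gives them over $O$. Acyclicity lifts by Nakayama's lemma.\qed

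\pp{generating}
Let $O$ be local, let $\ka$ be an acyclic Azumaya algebra on $\Xs_O$, and put $A=\Gamma(\ka)$. We call $\ka$ {\it generating} if, on both $X_O$ and $X'_O$, the map
$$R\Gamma(\ka\otimes G)\otimes^L_A\ka\to\ka\otimes G$$
is an isomorphism for all vector bundles $G$. This holds for a given $G$ if $\ka\otimes G$ lies in the thick subcategory $\langle\ka\rangle$ of the derived category of right $\ka$-modules generated by $\ka$. It suffices to test the non-negative powers of an ample line bundle, since these generate all perfect complexes.

The cone of the above map is bounded above, has coherent cohomology, and commutes with Tor-independent base change. So the property is preserved by such base changes and, by Nakayama's lemma, it is also reflected by local ones. This applies to flat maps, to maps between admissible schemes, and to the reduction in Lemma \ref{rigid}.

A vector bundle $E$ on $\Xs_O$ is {\it tilting} if $\sEnd(E)$ is acyclic and generating. Then $E$ is a tilting generator in the usual sense on either side. So $R\Hom(E,-)$ identifies both $\Db(X_O)$ and $\Db(X'_O)$ with the bounded derived category of finite $A$-modules, with inverse $-\otimes^L_AE$ (cf.\ \cite[Lemma 1.2]{Ka2}). As $X_O$ is regular and $A$ is Cohen--Macaulay, $A$ has global dimension $\dim O$.

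\pp{system}
These notions make sense for any diagram $X\to Y\leftarrow X'$ of small, locally projective resolutions with trivial canonical bundle of a normal complex space $Y$. Indeed, by relative GAGA, coherent sheaves near the fibre over $y$, and their cohomology, are those of a projective scheme over the excellent henselian ring $\ko_{Y,y}$. Being tilting is open in $y$, since generation is witnessed by finitely many exact triangles and direct sum decompositions.

Let $\kt$ be the sheaf of sets on $Y$ whose stalks are the isomorphism classes of tilting bundles. A {\it tilting system} is a global section of $\kt$. It is given by an open cover $Y=\bigcup Y_i$ and tilting bundles $E_i$ on $\Xs_{Y_i}$ that are isomorphic locally on $Y_i\cap Y_j$. No cocycle condition is imposed.

\section{Quantization}\label{quant}

In this section $k$ is algebraically closed of characteristic $p>2$. The goal is Proposition \ref{global}, which attaches to each integer $a$ a compatible family of germs of Azumaya algebras along the whole of $Y_k$.

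\pp{setting}
Let $B$ be a $k$-scheme of finite type, not necessarily separated. Let $\kz$ be an $\ko_B$-algebra that is locally of the form $\ko_B[z_1,\ldots,z_{2n}]/(z_i^p-b_i)$. Differential forms on $\kz$ are taken relative to $\ko_B$. Any $2n$ sections whose differentials form a basis of $\Omega^1$ can serve as coordinates $z_i$. Inspection of monomials shows that $\ker(d)=\ko_B$, that $d\kz\subset\Omega^1$ is a subbundle, and that a closed form $\sum\alpha_idz_i$ is locally exact if and only if $\partial_{z_i}^{p-1}\alpha_i=0$ for all $i$.

Fix a one-form $\eta$ with $d\eta$ non-degenerate. A {\it Darboux chart} is a system of coordinates $x_1,\ldots,x_n,y_1,\ldots,y_n$ with $\eta\equiv\sum y_idx_i$ modulo $d\kz$. The Poisson bracket of $d\eta$ is $\{f,g\}=\sum(f_{y_i}g_{x_i}-f_{x_i}g_{y_i})$. Let $W(x,y)$ be the $\ko_B[[h]]$-algebra with generators $\hat x_i,\hat y_i$ and relations
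$$[\hat x_i,\hat x_j]=[\hat y_i,\hat y_j]=0,\quad[\hat y_i,\hat x_j]=h\delta_{ij},\quad\hat x_i^p=x_i^p,\quad\hat y_i^p=y_i^p .$$
It is free of rank $p^{2n}$. Sending $\hat x_i,\hat y_i$ to $x_i,y_i$ identifies $W(x,y)/h^2$ with the algebra $\kz_2:=\kz[h]/h^2$ with product $fg+\frac h2\{f,g\}$.

A {\it standard quantization} is an $h$-adically complete $\ko_B[[h]]$-algebra $\ka$ with an isomorphism $\ka/h^2\cong\kz_2$ that is \'etale locally isomorphic over $\kz_2$ to some $W(x,y)$.

\begin{lemma}\label{darboux}---
Darboux charts exist \'etale locally on $B$. For any two of them, $W(x,y)$ and $W(x',y')$ are locally isomorphic over $\kz_2$.
\end{lemma}

\prf The map $(x,y)\mapsto\sum y_idx_i$ from the $B$-scheme of coordinate systems to the vector bundle $\Omega^1/d\kz$ has the surjective differential $(a,b)\mapsto\sum(b_idx_i-a_idy_i)$. So it is smooth, and for existence we may assume $B=\Spec k$. Then $\kz$ is local with nilpotent maximal ideal $\mathfrak m$. By linear algebra there are coordinates such that, modulo $d\kz$,
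$$\eta-\sum y_idx_i\equiv\sum(b_idx_i-a_idy_i),\qquad a_i,b_i\in{\mathfrak m}^j,$$
with $j=2$. Replacing $(x,y)$ by $(x+a,y+b)$ turns the right hand side into $-\sum b_ida_i\in{\mathfrak m}^{2j-1}\Omega^1$. After finitely many steps it vanishes.

Now take two charts. Linear symplectic substitutions over $k$ lift to the algebras $W$, as $p$ is odd. So near a given closed point we may assume that $(x,w)$, where $w:=y'$, is a system of coordinates. Write $\sum y_idx_i+\sum x'_idw_i=d\psi$. With derivatives taken in the coordinates $(x,w)$, let the generators act on $\kz[[h]]$ by
$$\hat x_i\mapsto x_i,\quad\hat y_i\mapsto h\partial_{x_i}+y_i,\qquad\hat y'_i\mapsto w_i,\quad\hat x'_i\mapsto h\partial_{w_i}+x'_i .$$
Here $y_i=\partial_{x_i}\psi$ and $x'_i=\partial_{w_i}\psi$. For each of these derivatives $\partial$ we have
$$(h\partial+\partial\psi)^p=h^p\partial^p+h^{p-1}\partial^p(\psi)+(\partial\psi)^p=(\partial\psi)^p .$$
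Hence we get a left action $\rho$ of $W(x,y)$ and a commuting right action $\rho'$ of $W(x',y')$. Modulo $h$ both are multiplication. So any unit $e\in\kz$ is a free generator for both actions, and $\rho(\theta(f))e=\rho'(f)e$ defines an isomorphism $\theta:W(x',y')\to W(x,y)$.

It remains to choose $e$ such that $\theta$ is the identity on $\kz_2$. For $f\in\kz$ put $\xi_f=\sum\{f,x_i\}\partial_{x_i}$ and $\xi'_f=-\sum\{f,w_i\}\partial_{w_i}$. Modulo $h^2$,
$$\rho(f)=f+h(\xi_f+\tfrac12\dv\xi_f),\qquad\rho'(f)=f+h(\xi'_f+\tfrac12\dv\xi'_f),$$
where the divergence refers to the volume form $dx\wedge dw$. Indeed, the first formula holds for the generators, and its right hand side is multiplicative on $\kz_2$ because $\xi_f(g)-\xi_g(f)=\{f,g\}$. The second formula follows by symmetry. Now $\xi_f-\xi'_f=\{f,\cdot\,\}$ preserves the volume form $dx\wedge dy=J\,dx\wedge dw$, so its divergence is $-\{f,J\}/J$. Therefore $\rho(f)-\rho'(f)$ kills $e:=J^{(p+1)/2}$ modulo $h^2$.\qed

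\begin{proposition}\label{exist}---
If $H^1(B,\kz/\ko_B)=H^2(B,\kz/\ko_B)=0$, then a standard quantization exists and is unique up to isomorphism.
\end{proposition}

\prf Consider an automorphism $\hat x_i\mapsto\hat x_i+h^ju_i$, $\hat y_i\mapsto\hat y_i+h^jv_i$ of $W(x,y)$ with $j\geq2$. The commutation relations show that $\alpha=\sum(u_idy_i-v_idx_i)$, taken modulo $h$, is closed. Each commutator is divisible by $h$, and $jp\geq j+p$. So Jacobson's formula gives
$$(\hat x_i+h^ju_i)^p\equiv\hat x_i^p+h^{j+p-1}\partial_{y_i}^{p-1}u_i\pmod{h^{j+p}}.$$
Thus $\partial_{y_i}^{p-1}u_i=0$ and likewise $\partial_{x_i}^{p-1}v_i=0$ in $\kz$, and locally $\alpha=dg$. Modulo $h^{j+1}$ the automorphism is then ${\rm id}+h^j\{g,\cdot\,\}$. Every $g$ occurs, by conjugation with $1+h^{j-1}g$. Hence the automorphisms over $\kz_2$ have a complete central filtration with quotients $\kz/\ko_B$.

By Lemma \ref{darboux} the standard quantizations form a gerbe. Identifying isomorphisms that agree modulo $h^j$ gives a tower of gerbes. It starts with the trivial one for $j=2$, and each step is banded by $\kz/\ko_B$. By assumption, objects and isomorphisms lift at each step. The limit algebra is standard, because over an affine with a Darboux chart its truncations can be identified successively with those of $W(x,y)$.\qed

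\pp{twists}
Fix a reduction of the flop, an affine open set $V\subset Y_k$, and a one-form $\eta$ on $\Xs_V$ with $d\eta$ non-degenerate. Take $B=\Xs_V$ and $\kz=F_*\ko_B$, where $F$ is the absolute Frobenius. By Lemma \ref{vanish} there is a unique standard quantization $\ka$. By \ref{lift}, for each $a\in\IZ$ there is a unique locally free right $\ka$-module $L_a$ of rank one that reduces to $F_*L^a$. Uniqueness gives
\begin{equation}\label{period}
L_{a+p}\cong L_a\otimes_{\ko_B}L .
\end{equation}
Put $\ka_a=\sEnd_\ka(L_a)$. By Lemma \ref{rigid} {\it i)} we regard all these sheaves as vector bundles on $\Xs_{\ko(V)[[h]]}$. The algebra $\ka_a$ is acyclic, since $\ka_a/h=\kz$ is.

Let $\hat V=\Spec\ko(V)((h))$. On $\Xs_{\hat V}$ the algebra $\ka_a$ is Azumaya of degree $p^n$. Indeed, the Weyl algebra over ${\mathbb F}_p[h^{\pm1}]$ is Azumaya over its centre, so the determinant of $W\otimes W^{\rm op}\to\sEnd(W)$ is a unit times a power of $h$.

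The morphism $\hat V\to V$ is regular, as $V$ is excellent. Its fibre over a closed point $y$ is a single point $\hat y$ with residue field $k((h))$. All its geometric fibres are connected, because $\ko(V)((h))\otimes_{\ko(V)}D=D((h))$ is a domain whenever $D$ is a domain finite over $\ko(V)$.

\pp{sheaf}
For $T$ smooth over $Y_k$, let $\kr_T$ be the \'etale sheaf of sets associated with the presheaf of isomorphism classes of acyclic Azumaya algebras on $\Xs_{T'}$, for $T'\to T$ \'etale. Put $\kr=\kr_{Y_k}$. Then {\it $\kr_T$ is the pull-back of $\kr$}. It suffices to check this at a closed point $t$, lying over $y$ say. An \'etale local section through $t$ gives maps $\kr_y\to(\kr_T)_t\to\kr_y$ whose composition is the identity, and the second map is bijective by Lemma \ref{rigid}.

Now let $g:T\to V$ be affine and regular. By Popescu's theorem \cite{Po}, $T$ is a limit of smooth affine $V$-schemes. An acyclic Azumaya algebra $\cal B$ on $\Xs_T$ descends to one of them. There it is acyclic near the image of $T$, since the highest non-zero direct image commutes with base change. Any two such descents become isomorphic at a later stage. So $\cal B$ has a class $[{\cal B}]\in\Gamma(T,g^{-1}\kr)$, compatible with pull-back along $V$-morphisms.

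Recall also that $\Gamma(T,g^{-1}\kr)=\Gamma(V,\kr)$ if $g$ is faithfully flat and quasi-compact with geometrically connected fibres. Indeed, a section is constant on the geometric fibres, and so it descends \cite[VIII.9]{SGA}.

\begin{proposition}\label{global}---
For every $a\in\IZ$ there is a section $s_a\in\Gamma(Y_k,\kr)$ whose pull-back to $\hat V$ is $[\ka_a]$ for every pair $(V,\eta)$. Its germ at a closed point $y\in V$ is generating if and only if $\ka_a$ is generating at $\hat y$.
\end{proposition}

\prf By \ref{twists} and \ref{sheaf} the class $[\ka_a]$ descends to a section $s_a(V,\eta)\in\Gamma(V,\kr)$, compatibly with shrinking $V$. We have to show that it does not depend on $\eta$.

Given $\eta_0$ and $\eta_1$, put $\eta_\tau=(1-\tau)\eta_0+\tau\eta_1$, where $\tau$ is the coordinate on ${\mathbb A}^1$. The $p$-th power of $\det(d\eta_\tau)/\det(d\eta_0)\in\Gamma(\kz)[\tau]$ is a function on $V\times{\mathbb A}^1$. Its non-vanishing locus $C$ is affine, contains $V\times\{0,1\}$, and has geometrically connected fibres over $V$. The construction in \ref{twists} applies to $B=\Xs_C$, the pull-back of $\kz$, and $\eta_\tau$. It gives an algebra over $\hat C$, whose class descends first to $C$ and then to a section $s\in\Gamma(V,\kr)$. By uniqueness, this algebra restricts at $\tau=0$ and $\tau=1$ to the algebras $\ka_a$ of $\eta_0$ and $\eta_1$. Hence $s_a(V,\eta_0)=s=s_a(V,\eta_1)$.

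The last assertion follows from the base change property in \ref{generating}.\qed

\section{Generation}\label{gen}

The algebra $\ka_a$ need not be generating for every $a$. We show that $L_a$ is a direct summand of a multiple of $L_{a+1}$ for all but boundedly many $a$ in a long interval. The reason is that each exception contributes a trace on one algebra interpolating all the $\ka_a$, and that traces can be counted in the classical limit.

Throughout this section we fix a pair $(V,\eta)$ over $\IC$ as in Lemma \ref{exact} and a point $y\in V(\IC)$. We keep the same letters for their reductions.

\pp{flows}
Work over $\IC$ with $r\leq\infty$, or over $k$ with $r<p$. For a unit $v$ of $\ko[t]/t^{r+1}$ (of $\ko[[t]]$ if $r=\infty$), let $\varphi_v$ be the flow of the time dependent Hamiltonian $\log v$. This is the unique $t$-linear map that is the identity modulo $t$ and satisfies
\begin{equation}\label{ode}
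\partial_t\varphi_v(f)=\varphi_v\big(\partial_tf+v^{-1}\{v,f\}\big)\pmod{t^r}.
\end{equation}
It is a Poisson automorphism, and (\ref{ode}) gives $\varphi_v\varphi_{v'}=\varphi_{v*v'}$ with $v*v':=\varphi_{v'}^{-1}(v)v'$. The units form a sheaf of groups $\kg_r$ under $*$. The filtration by the subgroups $\{v\equiv1\bmod t^j\}$ has first quotient $\ko^*$, and its further quotients are central and isomorphic to $\ko$.

By \ref{vanish} and \ref{lift}, $L$ lifts to a unique $\kg_r$-torsor on $\Xs_V$. Represent it by a cocycle $v_{\alpha\beta}$ on an affine cover. Gluing by $f\mapsto\varphi_v(f)$ gives a Poisson deformation $\kx_r$ of $\Xs_V$, the {\it twistor deformation}. Gluing by $f\mapsto\varphi_v(v^{\pm1}f)$ gives line bundles $\kl^{\pm1}$ on it.

\begin{lemma}\label{twistor}---
Over $\IC$ there are an integer $m$ and sections $s_i^\pm\in\Gamma(\kx_\infty,\kl^{\pm1})$ with $\sum s_i^-s_i^+=t^m$.
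\end{lemma}

\prf We may restrict to the part $\kx$ of $\kx_\infty$ supported on $X_V$, as this does not change the sections. Forms are taken relative to $\IC[[t]]$. By Cartan's formula $\partial_t\varphi_v(\eta)\equiv-d\log\varphi_v(v)$ modulo exact forms, and the right hand side is independent of $t$ modulo exact forms. Hence $\varphi_v(\eta)-\eta\equiv-t\,d\log\varphi_v(v)$. The $\varphi_v(v)$ are the transition functions of $\kl$. So $t\,c_1(\kl)\in H^1(\kx,\Omega^1)$ comes from $H^1(\kx,d\ko)$. This group vanishes, because $H^1(\kx,\ko)=0$ and constant Zariski sheaves are flasque. Thus $t\,c_1(\kl)=0$.

The ring $O=\Gamma(\kx,\ko)$ is topologically of finite type over $\IC[[t]]$. As $L$ is ample, $\kx$ is the completion of a projective $O$-scheme $\bar\kx$ on which $\kl$ is ample. Suppose that the fibre over a closed point of $\Spec O[1/t]$ contains a curve. The residue field of this point is finite over $\IC((t))$, and $O$ maps to its valuation ring $D$. Pull $t\,c_1(\kl)=0$ back to the normalized closure of the curve in $\bar\kx\otimes_OD$, using the theorem on formal functions. On the generic fibre this says that $\kl$ has degree zero, which is absurd. So $\bar\kx[1/t]$ is finite over $O[1/t]$, hence affine, and products of sections of $\kl^{-1}$ and $\kl$ generate the unit ideal of $O[1/t]$.\qed

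\begin{lemma}\label{traces}---
There is a constant $c$ such that, after enlarging $R$, all reductions satisfy
$$\dim_k\ \ko(V)\big/\big({\mathfrak m}_y^{[p]}+\{\ko(V),\ko(V)\}\big)\leq c .$$
Here ${\mathfrak m}_y^{[p]}$ is the ideal generated by the $p$-th powers of the elements of ${\mathfrak m}_y$.
\end{lemma}

\prf Over $\IC$ write $\ko(V)=\IC[z_1,\ldots,z_N]/{\mathfrak a}$ with $y=0$. Lift $\{z_i,\cdot\,\}$ to a vector field $\xi_i$ on $\IC^N$. In the Weyl algebra $D$ of $\IC^N$ consider the right ideal ${\mathfrak r}={\mathfrak a}D+\sum\xi_iD$. Let ${\mathfrak b}\subset\IC[z,\zeta]$ be generated by $\mathfrak a$ and the symbols of the $\xi_i$. Its zero set is the union of the conormal bundles of the leaves, so it has dimension $N$.

Choose a monomial order that compares degrees in $\zeta$ first. The monomials outside the initial ideal of $\mathfrak b$, called standard, are linearly independent modulo $\mathfrak b$. So there is a constant $c$ such that, for every $p$, at most $cp^N$ of them have all exponents $<p$. Every element of $\mathfrak b$ that is homogeneous in $\zeta$ is the symbol of an element of $\mathfrak r$. Hence each of the finitely many generators of the initial ideal is the leading term of an element of $\mathfrak r$. Enlarge $R$ so that these elements, and their expressions in the generators of $\mathfrak r$, are defined over $R$. Then $D_k/({\mathfrak r}+(z_i^p,\partial_i^p))$ is spanned by standard monomials with exponents $<p$, so it has dimension $\leq cp^N$.

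On the other hand $D_k/(z_i^p,\partial_i^p)=\End_k(M)$ for $M=k[z]/(z_i^p)$. So the same quotient is $\Hom_k(M,\bar M)$ with $\bar M=M/({\mathfrak a}M+\sum\xi_iM)$. As $\dim M=p^N$, we get $\dim\bar M\leq c$. The space in the lemma is a quotient of $\bar M$.\qed

Call $a$ {\it bad at $y$} if, over the local ring of $\hat V$ at $\hat y$, the module $L_a$ is not a direct summand of a finite sum of copies of $L_{a+1}$.

\begin{proposition}\label{bad}---
Let $m$ and $c$ be as above and let $r$ be a positive integer. After enlarging $R$, in every reduction at most $mc$ of the integers $0,\ldots,r$ are bad at $y$.
\end{proposition}

\prf Enlarge $R$ so that $r!$ is invertible and the cocycle $v_{\alpha\beta}$ and the identity of Lemma \ref{twistor}, taken modulo $t^{r+1}$, are defined over $R$. Fix a reduction.

{\it Step 1: Polynomial sequences.} For a sequence $f$ put $f^+(a)=f(a+1)$ and $\Delta f=f^+-f$. For $j\leq r$ let $\kp_j$ be the sheaf of sequences $f:\{0,\ldots,j\}\to\ka$ such that $\Delta^if$ takes values in $h^i\ka$ for all $i\leq j$. Let $t$ be the sequence $a\mapsto ah$. Newton's interpolation formula gives
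$$\kp_j=\ka[t]\big/\textstyle\prod_{a=0}^j(t-ah),\qquad\kp_j/h=\kz[t]/t^{j+1}.$$
A sequence $f$ lies in $\kp_j$ if and only if $\Delta f\in h\kp_{j-1}$, and $h^{-1}\Delta$ reduces to $\partial_t$ modulo $h$.

Let $\kg$ be the sheaf of sequences $u:\{0,\ldots,r+1\}\to\ka^*$ with $u(0)=1$ and $v_u:=u^{-1}u^+\in\kp_r$. The map $u\mapsto v_u$ is a bijection onto $\kp_r^*$. For $f\in\kp_j$ we have
\begin{equation}\label{diff}
\Delta(ufu^{-1})=u\big(\Delta f+[v_u,f^+]v_u^{-1}\big)u^{-1},
\end{equation}
and the expression in parentheses lies in $h\kp_{j-1}$. By induction on $j$, $\Ad(u)$ preserves $\kp_j$. It is bijective: if we filter by the position $i$ of the first non-zero value, the graded pieces are the $h^i\ka$, on which it acts by $\Ad(u(i))$. The formulae
$$v_{uu'}=\Ad(u')^{-1}(v_u)\,v_{u'},\qquad v_{u^{-1}}=\Ad(u)(v_u^{-1})$$
now show that $\kg$ is a group under pointwise multiplication. Comparing (\ref{diff}) with (\ref{ode}), we see that $\Ad(u)$ reduces modulo $h$ to $\varphi_v$, where $v=v_u\bmod h$. Hence $u\mapsto v$ is a homomorphism $\kg\to\kg_r$.

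{\it Step 2: Interpolating the $\ka_a$.} Filter $\kg$ by the conditions $u(a)\equiv1\bmod h^j$ for all $a$. The first quotient is $\kz^*$, since $u(a)\equiv u(1)^a\bmod h$. The $j$-th further quotient is central, and $u\mapsto h^{-j}(v_u-1)$ identifies it with the sheaf of polynomial maps $\{0,\ldots,r\}\to\kz$ of degree $\leq j$. This is a sum of copies of $\kz$. By \ref{lift}, $L$ lifts to a cocycle $u_{\alpha\beta}$ in $\kg$. By uniqueness, $u_{\alpha\beta}(a)$ defines $L_a$, and the image of the cocycle in $\kg_r$ defines the reduction of $(\kx_r,\kl)$.

Glue copies of $\kp_r$ by $f\mapsto ufu^{-1}$, by $f\mapsto u^+fu^{-1}$ and by $f\mapsto uf(u^+)^{-1}$. We obtain sheaves
$$\kp\subset\prod_{a=0}^r\ka_a,\quad\kp^+\subset\prod_{a=0}^r\sHom_\ka(L_a,L_{a+1}),\quad\kp^-\subset\prod_{a=0}^r\sHom_\ka(L_{a+1},L_a).$$
The inclusions become equalities after inverting $h$. Modulo $h$ the three sheaves are $\ko_{\kx_r}$, $\kl$ and $\kl^{-1}$, and all global sections of these lift. For the first two we compute on $X_V$, where $H^1(\ko)=H^1(L)=0$. For the third we compute on $X'_V$, where $H^1(L^{-1})=0$. Thus the two-sided ideal $I=\Gamma(\kp^-)\Gamma(\kp^+)$ of $P=\Gamma(\kp)$ contains an element congruent to $t^m$ modulo $hP$.

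{\it Step 3: Counting traces.} The algebra $P$ is finite over the central subring $\ko(V)[[h]]$. Recall that $\ko(V)$ acts on $\kz$ through Frobenius. Consider the finite $k[[h]]$-module
$$Q=P\big/\big(I+{\mathfrak m}_yP+h^{-1}[P,P]\big),$$
where $[P,P]$ is the span of all commutators. The $k[t]$-module $Q/hQ$ is killed by $t^m$, and $Q/(h,t)Q$ is a quotient of the space in Lemma \ref{traces}. Hence $\dim_{k((h))}Q[1/h]\leq mc$.

On the other hand $Q[1/h]=\bigoplus_aB_a/[B_a,B_a]$, where $B_a$ is the quotient of $\End(L_a)[1/h]$ by ${\mathfrak m}_y$ and by the maps that factor through a sum of copies of $L_{a+1}$. By Nakayama's lemma $B_a\ne0$ if $a$ is bad. A non-zero finite-dimensional algebra is not spanned by commutators, since over the algebraic closure it maps onto a matrix algebra. So each bad $a$ contributes at least one to the dimension.\qed

\begin{lemma}\label{string}---
There is an integer $\ell\geq1$ such that, after enlarging $R$, in all reductions and for all $a\in\IZ$ we have $L_a\in\langle L_{a-\ell},\ldots,L_{a-1}\rangle$ on $X_{\hat V}$ and $L_a\in\langle L_{a+1},\ldots,L_{a+\ell}\rangle$ on $X'_{\hat V}$.
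\end{lemma}

\prf Put $d=2n+1$. Over $\IC$ choose exact sequences of vector bundles on $X_V$
$$0\to M_i\to(L^{-\ell_i})^{\oplus n_i}\to M_{i-1}\to0,\qquad i=1,\ldots,d,$$
with $M_0=\ko$, $\ell_i>0$ and $H^{>0}(M_{i-1}\otimes L^{\ell_i})=0$, and spread them out over $R$. In a reduction put $\km_0=L_a$. Suppose that $\km_{i-1}$ is a locally projective $\ka$-module reducing to $F_*(M_{i-1}\otimes L^a)$. By the vanishing, the $i$-th surjection, twisted by $L^a$, lifts to a surjection $L_{a-\ell_i}^{\oplus n_i}\to\km_{i-1}$. Let $\km_i$ be its kernel. The resulting class in ${\rm Ext}^d_\ka(L_a,\km_d)=H^d(\sHom_\ka(L_a,\km_d))$ vanishes, as the fibres of $\pi$ have dimension $<d$. So $L_a$ is a direct summand of the complex formed by the $L_{a-\ell_i}^{\oplus n_i}$. Argue in the same way on $X'$ with $L^{-1}$, and let $\ell$ be the largest of all the $\ell_i$.\qed

\section{Tilting Systems}\label{tilt}

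We now lift the sections $s_a$ to characteristic zero and split the algebras there. Splitting them in characteristic $p$ is a delicate matter (cf.\ \cite{KT}). Over $\IC$ the obstructions are topological, and they vanish for large $p$.

\begin{theorem}\label{systems}---
Every projective symplectic flop admits a tilting system.
\end{theorem}

\prf {\it Step 1: Choice of $p$ and $a$.} Choose a point $y_i$ on each of the finitely many leaves of $Y$, and a pair $(V_i,\eta_i)$ around it. Let $b$ be the sum of the corresponding bounds $mc$ in Proposition \ref{bad}. Let $\ell$ be as in Lemma \ref{string} for all the $V_i$, and put $r=(b+1)\ell$.

The sheaves $\kn:=R^2\pi_*\IZ$ and $R^3\pi_*\IZ$ on $Y(\IC)$ are constructible. So a single positive integer kills the torsion in all their stalks and in $H^1(Y,\kn)$. Enlarge $R$ so that this integer and $2$ are invertible, the $y_i$ are defined over $R$, and \ref{bad} and \ref{string} apply at every $y_i$. Fix a reduction, of characteristic $p$.

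At most $b$ of the integers $0,\ldots,r$ are bad at some $y_i$. Hence there are $\ell$ consecutive integers $a-\ell,\ldots,a-1$ that are bad at none. At $\hat y_i$ the modules $L_{a-\ell},\ldots,L_a$ then all lie in $\langle L_a\rangle$. By Lemma \ref{string} and (\ref{period}), for all $j\geq0$ the category $\langle L_a\rangle$ contains $L_a\otimes L^j$ on $X$ and $L_a\otimes L^{-j}$ on $X'$. Applying the Morita equivalence $\sHom_\ka(L_a,-)$, we see that $\ka_a$ is generating at $\hat y_i$. By Proposition \ref{global}, $s_a$ is generating at the reduction of each $y_i$.

{\it Step 2: Lifting.} Let $\Lambda$ be the strict henselization of $R$ at the chosen point. It is a regular local ring with residue field $k$, and we embed it into $\IC$ over $R$. Define the \'etale sheaf $\kr_\Lambda$ on $Y_\Lambda$ as in \ref{sheaf}. By Lemma \ref{rigid} its restriction to $Y_k$ is $\kr$. Since $Y_\Lambda$ is proper over $\Lambda$, the proper base change theorem for sheaves of sets \cite[XII.5]{SGA} gives
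$$\Gamma(Y_\Lambda,\kr_\Lambda)=\Gamma(Y_k,\kr).$$
So $s_a$ lifts. Pulling back to $\IC$, we obtain an analytic open cover $Y=\bigcup Y_\alpha$ and acyclic Azumaya algebras ${\cal B}_\alpha$ of degree $p^n$ on $\Xs_{Y_\alpha}$ that are locally isomorphic on overlaps. The germ at $y_i$ is a flat base change of the germ of the lift at the reduction of $y_i$. So it is generating by \ref{generating}.

{\it Step 3: Generation everywhere.} Let $y$ lie on a leaf of dimension $d$. Choose local functions $f_1,\ldots,f_d$ whose Hamiltonian vector fields span the tangent space of the leaf at $y$. Composing their flows gives local automorphisms $g_\tau$, for small $\tau\in\IC^d$, of the diagram $X\to Y\leftarrow X'$. The points $g_\tau(y)$ fill a neighbourhood of $y$ in the leaf. The family $g_\tau^*{\cal B}_\alpha$ and the constant family agree at $\tau=0$. By Lemma \ref{rigid} they are isomorphic near $(y,0)\in Y\times\IC^d$. So ${\cal B}_\alpha$ is generating at $g_\tau(y)$ if and only if it is generating at $y$. Each leaf is connected and contains one of the $y_i$. Hence the ${\cal B}_\alpha$ are generating everywhere.

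{\it Step 4: Splitting.} The exponential sequence gives $R^1\pi_*\ko_X^*=\kn$ and $R^2\pi_*\ko_X^*=R^3\pi_*\IZ$. The Brauer class of ${\cal B}_\alpha$ is killed by $p^n$, so by the choice of $p$ it vanishes locally on $Y$. After refining the cover, ${\cal B}_\alpha\cong\sEnd(E_\alpha)$ on $X_{Y_\alpha}$ for bundles $E_\alpha$ of rank $p^n$. Locally on overlaps these bundles differ by a line bundle. So the classes $c_1(E_\alpha)$ define a global section of $\kn/p^n\kn$. Neither $\kn$ nor $H^1(Y,\kn)$ has $p$-torsion, so this section lifts to some $\gamma\in\Gamma(Y,\kn)$. Refine the cover again and twist the $E_\alpha$ so that $c_1(E_\alpha)=\gamma$. If now $E_\alpha\cong E_\beta\otimes N$ near a fibre, then $p^nc_1(N)=0$, and hence $N$ is trivial near that fibre. Thus the $E_\alpha$ are locally isomorphic on overlaps.

Finally, extend $E_\alpha$ to $X'_{Y_\alpha}$ as the reflexive hull of $\pi'^*\pi_*E_\alpha$. This is a reflexive module of rank $p^n$ over ${\cal B}_\alpha$, which is locally a matrix algebra. So it is locally a sum of reflexive sheaves of rank one, hence locally free, and its endomorphism algebra is ${\cal B}_\alpha$. The local isomorphisms extend to $X'$ by Hartogs' theorem. Therefore the $E_\alpha$ form a tilting system.\qed

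\section{Birational Manifolds}\label{birat}

The bundles of a tilting system need not glue. The equivalences they define always do.

\begin{proposition}\label{glue}---
A tilting system on a diagram $X\to Y\leftarrow X'$ as in \ref{system} defines a $\IC$-linear exact equivalence $\Phi:\Db(X)\to\Db(X')$ with a natural isomorphism $\Phi(G)|_U\cong G|_U$.
\end{proposition}

\prf Let $(E_i)$ represent the system. Put $A_i=\pi_*\sEnd(E_i)$ and $B_{ij}=\pi_*\sHom(E_i,E_j)$. By Hartogs' theorem these sheaves and their composition laws do not change if $\pi$ is replaced by $\pi'$. As $E_i$ and $E_j$ are locally isomorphic, $B_{ij}$ is an invertible bimodule.

Let ${\rm Mod}(A)$ be the category of families $(M_i)$, where $M_i$ is a sheaf of right $A_i$-modules on $Y_i$, with isomorphisms $M_j\otimes_{A_j}B_{ij}\cong M_i$ on $Y_i\cap Y_j$ that are compatible with composition. Over $Y_i$ this is just the category of $A_i$-modules. It is a Grothendieck category, and extensions by zero of local free modules provide enough flat objects. The functor
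$$\Psi:{\rm Mod}(\ko_X)\to{\rm Mod}(A),\qquad G\mapsto(\pi_*\sHom(E_i,G))$$
has a left adjoint $\Theta$, obtained by gluing the sheaves $\pi^{-1}M_i\otimes_{\pi^{-1}A_i}E_i$ by means of the evaluation maps.

The derived functors $L\Theta$ and $R\Psi$ are adjoint and commute with restriction to open subsets of $Y$. They preserve bounded complexes with coherent cohomology, by Grauert's theorem and because the stalks of $A_i$ have global dimension $\dim Y$. On such complexes the unit and the counit are isomorphisms. Indeed, this can be checked over each $y\in Y$, where by relative GAGA it is the statement at the end of \ref{generating}. Thus $R\Psi$ is an equivalence from $\Db(X)$ to the bounded coherent derived category of ${\rm Mod}(A)$. The same holds for $X'$, and we put $\Phi=L\Theta'\circ R\Psi$. Over $U$ the two pairs of functors coincide.\qed

\begin{theorem}\label{main}---
Let $f:X\dashrightarrow X'$ be a birational map between smooth complex projective varieties that carry holomorphic symplectic forms. Then there is an equivalence
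$$\Phi:\Db(X)\stackrel{\sim}{\longrightarrow}\Db(X').$$
Outside closed subsets of codimension $\geq2$ it is naturally isomorphic to $f_*$.
\end{theorem}

\prf By Kawamata \cite{Kw2}, a birational map between terminal $\mathbb Q$-factorial projective varieties with nef canonical class is a composition of flops between such varieties. By Namikawa \cite[Cor.~1]{N3}, a flop of a smooth projective symplectic variety is smooth. So $f$ is a composition of projective symplectic flops. Apply Theorem \ref{systems} and Proposition \ref{glue} to each of them.\qed

In the next theorem, assertion {\it i)} is not new: restricted to a curve through the origin it is \cite[Thm.~4.6]{H1}. The other two assertions say that the isomorphism extends over the whole base as a derived equivalence.

\begin{theorem}\label{family}---
Let $X$ and $X'$ be birational projective irreducible symplectic manifolds. There is an identification $\Def(X)\cong\Def(X')$ such that, over a small representative $S$ of this germ, the universal deformations $\kx$ and $\kx'$ have the following properties.
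\begin{itemize}
\item[i)] They are isomorphic over the complement of a proper closed analytic subset $\Sigma\subset S$.
\item[ii)] There is an equivalence $\Phi:\Db(\kx)\to\Db(\kx')$ which over $S\setminus\Sigma$ is induced by this isomorphism.
\item[iii)] For every $s\in S$ there is an equivalence $\Phi_s:\Db(\kx_s)\to\Db(\kx'_s)$ with $\Phi\circ i_{s*}\cong i'_{s*}\circ\Phi_s$, where $i_s$ and $i'_s$ are the inclusions of the fibres.
\end{itemize}
\end{theorem}

\prf As before it suffices to treat one flop. By \cite[Thm.~2.2]{N1}, $\Def(Y)$ is smooth of the same dimension as $\Def(X)$, and $\pi$ extends to a morphism of the Kuranishi families over a map $\Def(X)\to\Def(Y)$. The differential of this map is injective, because the restriction $H^1(X,T_X)\to H^1(U,T_U)$ is injective and factors through it. Hence $\Def(X)\cong\Def(Y)\cong\Def(X')$, and we get a diagram $\kx\to\ky\leftarrow\kx'$ of flat families over $S$.

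After shrinking $S$, both maps are small on every fibre and satisfy $R\pi_*\ko=\ko$. The exponential sequence shows that $L$ extends locally on $\ky$, so both maps are locally projective. Let $\Sigma$ be the set of $s$ for which one of them contracts a curve in the fibre over $s$. A general deformation contains no curves \cite[1.17]{H1}, so $\Sigma\ne S$. This gives {\it i)}.

By Lemma \ref{rigid} and \ref{generating}, the sheaf $\kt$ of $\ky$ restricts to the sheaf $\kt$ of $Y$. A section of a sheaf over the compact set $Y$ extends to a neighbourhood. So after shrinking $S$ the tilting system of Theorem \ref{systems} extends to $\ky$. By \ref{generating} it restricts to a tilting system on every fibre. Proposition \ref{glue} now gives $\Phi$ and the $\Phi_s$. The $A_i$ are flat over $S$ and commute with restriction to fibres, so $R\Psi$ and $L\Theta'$ commute with direct images from the fibres.\qed

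\bigskip
{\bf Application.} The equivalences also exist for twisted sheaves. If $H^3(X,\IZ)$ is torsion free, the following covers all Brauer classes. For ${\rm K3}^{[n]}$-type it is the twisted theorem of \cite{MSYZ}.

\begin{corollary}---
In the situation of Theorem \ref{main}, let $\beta\in H^2(X,\ko_X)\cong H^2(X',\ko_{X'})$. Then $\Db(X,\exp\beta)\cong\Db(X',\exp\beta)$.
\end{corollary}

\prf For a flop both groups equal $H^2(Y,\ko_Y)$. So $\exp\beta$ is represented by a \v Cech cocycle with values in $\ko_Y^*$ on a refinement of the cover $(Y_i)$. Twist the compatibility condition in the definition of ${\rm Mod}(A)$ by this cocycle. The rest of the proof of Proposition \ref{glue} is local on $Y$.\qed

\section{Non-projective Manifolds}\label{nonproj}

Tilting systems are locally constant in locally trivial families, so they can be carried from projective flops to non-projective ones. Let $X$ be irreducible symplectic, with Beauville form $q$, positive cone $\kc_X$ and K\"ahler cone $\kk_X$. We use $q$ to regard classes of curves as elements of $H^2(X,{\mathbb Q})$, and we identify the second cohomology of bimeromorphic models as in \cite[Lemma 2.6]{H1}. We need three known results.

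\pp{chambers}
The K\"ahler cones of the bimeromorphic irreducible symplectic models of $X$ are chambers of an arrangement of hyperplanes $z^\perp$ in $\kc_X$, where the $z$ are integral $(1,1)$-classes with $q(z)<0$ \cite{AV}. The arrangement is locally finite if $b_2\geq5$ (see \cite[proof of Prop.~4.8]{ASV}). If $b_2\leq4$ and $X$ is not projective, the Picard number is at most one and there is at most one hyperplane. Each face of $\kk_X$ of codimension one inside $\kc_X$ is orthogonal to a curve \cite{Bou,H2}.

\pp{contract}
If $z^\perp$ supports such a face, there is a bimeromorphic morphism $\pi:X\to Y$ onto a normal compact K\"ahler space that contracts exactly the curves of class proportional to $z$. For $b_2\geq6$ this is due to Bakker and Lehn \cite[Thm.~1.4]{BL}. For arbitrary $b_2$, apply the transcendental base-point-free theorem \cite[Thm.~1.4]{HX} to a very general class on the face. In our case it says that a nef and big class on $X$ is the pull-back of a K\"ahler class under a contraction.

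\pp{lt}
Let $S\subset\Def(X)$ be the smooth hypersurface along which $z$ stays of type $(1,1)$. Then $\pi$ extends to a morphism $\kx\to\ky$ over $S$, where $\ky\to S$ is a locally trivial deformation of $Y$ \cite[Thm.~1.1]{BL}. There are points $s\in S$ arbitrarily close to $0$ for which $\kx_s$ and $\ky_s$ are projective \cite[Sect.~4]{BL}.

\begin{theorem}\label{kaehler}---
If $X$ and $X'$ are bimeromorphic irreducible symplectic manifolds, then $\Db(X)\cong\Db(X')$.
\end{theorem}

\prf If $X$ is projective then so is $X'$, and Theorem \ref{main} applies. Otherwise join $\kk_X$ to $\kk_{X'}$ by a general segment. It crosses finitely many hyperplanes, one at a time. If it crosses none, the bimeromorphic map preserves a K\"ahler class and is an isomorphism by a theorem of Fujiki (cf.\ \cite[Sect.~9]{H1}). By induction it suffices to construct a symplectic flop $X\to Y\leftarrow X^+$ with a tilting system such that $X^+$ is irreducible symplectic and $\kk_{X^+}$ is the next chamber.

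{\it Step 1: The contraction.} Let $\pi:X\to Y$ be the contraction \ref{contract} of the first face crossed, and let $\beta$ be the pull-back of a K\"ahler class of $Y$. Then $\beta\in\kc_X$ is nef and vanishes exactly on the contracted curves. By \ref{chambers} it lies on this face and on no other, so it lies in the interior of the face. Choose $L$ with $c_1(L)=\pm z$ such that $\beta+\varepsilon c_1(L)$ is K\"ahler for small $\varepsilon>0$. Then $L$ is $\pi$-ample, and $\beta-\varepsilon c_1(L)$ lies in the next chamber.

The morphism $\pi$ is small. Indeed, for a prime divisor $D$ the form $q(D,\cdot\,)$ is positive on $\kk_X$ and on $\kk_{X'}$ \cite[1.11]{H1}, and hence on the segment. If $D$ were contracted, then $\int_D\beta^{2n-1}=0$, so $q(D,\beta)=0$ by Fujiki's relation. Being non-negative on the face, $q(D,\cdot\,)$ would vanish on all of it, and in particular at a point of the segment.

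{\it Step 2: The flop.} Take $\kx\to\ky$ over a small ball $S$ as in \ref{lt}, and extend $L$ to a line bundle $\kl$ on $\kx$. Cover $\ky$ by finitely many product charts $V_i\times S$. As $\kx\to\ky$ is small, the horizontal coordinate vector fields of a chart lift to $\kx$. After shrinking the charts, their flows trivialize $\kx$ over each chart. Locally on $\ky$ the bundle $\kl$ is then constant too, since line bundles near a fibre are determined by their Chern classes.

Let $s$ be a point as in \ref{lt}. The small extremal contraction $\kx_s\to\ky_s$ has a flop ${\rm Proj}\bigoplus_{j\geq0}\pi_*\kl_s^{-j}$ by \cite{BCHM}, and this flop is smooth by \cite[Cor.~1]{N3}. By local triviality, $\kx^+={\rm Proj}\bigoplus_{j\geq0}\pi_*\kl^{-j}$ exists over all of $\ky$ and is locally a product. Its central fibre $X^+$ is a small resolution of $Y$ on which $L^{-1}$ is relatively ample. So $\beta-\varepsilon c_1(L)$ is a K\"ahler class on $X^+$. Therefore $X^+$ is irreducible symplectic \cite[2.5]{H1}, and its K\"ahler cone is the next chamber.

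{\it Step 3: The tilting system.} Let $\kt$ be the sheaf of \ref{system} for $\kx\to\ky\leftarrow\kx^+$. By Lemma \ref{rigid} it restricts to the corresponding sheaf on each fibre, and it is constant along every slice $\{v\}\times S$ of every chart. Choose $V'_i\Subset V_i$ that still cover $Y$. Shrink $S$ so that the $V'_i\times S$ cover $\ky$, and so that any slice of $V'_i\times S$ meeting $V'_j\times S$ is contained in $V_j\times S$.

Choose $s$ as in \ref{lt} in this smaller ball. Theorem \ref{systems} gives a section of $\kt$ over $\ky_s$. Extend it along the slices to a section $e_i$ over each $V_i\times S$. Given a point of $(V'_i\times S)\cap(V'_j\times S)$, consider the slice through it in the $i$-th chart. Both $e_i$ and $e_j$ are defined on this slice, $\kt$ is constant on it, and the two sections agree over $s$. So they agree at the given point. Hence the $e_i$ glue to a section over $\ky$, and its restriction to $Y$ is a tilting system. Proposition \ref{glue} completes the proof.\qed

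\section{Further Remarks}

The equivalences constructed here depend on a decomposition into flops and, for each flop, on the reduction, the integer $a$ and the class $\gamma$. We do not claim that they are canonical, and we do not compute their kernels.

The conjecture of Bondal--Orlov and Kawamata for strict Calabi--Yau manifolds is not addressed. Proposition \ref{glue} applies to them as well, but the symplectic form is essential for Theorem \ref{systems}, both to construct the algebras and to show that they generate.

\end{document}
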